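# Tabularity above K4 and local tabularity above Int are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two open decision problems about properties of logics. No algorithm decides whether a finitely axiomatized normal extension of K4 is tabular, or whether it is locally tabular. This holds already for logics of width two, and both properties are decidable in width one. No algorithm decides whether a finitely axiomatized superintuitionistic logic is locally tabular. Equivalently, local finiteness of finitely based varieties of Heyting algebras is undecidable.

## 1. Introduction

A logic is *tabular* if it is the logic of a finite frame. It is *locally tabular* if, for every $k$, it has finitely many inequivalent formulas in $k$ variables. A property is *decidable above* $L_0$ if one can decide, given $\varphi$, whether the extension of $L_0$ by the axiom $\varphi$ has the property. All modal logics below are normal.

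### Previous results

Kripke completeness, the finite model property and decidability are undecidable properties above K4 [7, Ch. 17]. Chen and Takahashi [8] recently proved that these and many other properties, including local tabularity, are undecidable above the tense logic $\mathsf{K4}_t$. The following two problems remained open.

*Tabularity above K4.* Tabularity is decidable above Int and S4, which have only three and five pretabular extensions (Maksimova; Esakia and Meskhi; see [7, Ch. 12]). It is undecidable above K [5, 9] and above $\mathsf{K4}_t$ [6]. Blok [2] showed in 1980 that K4 has continuum many pretabular extensions. His results also imply that coincidence with a *fixed* tabular logic is decidable above K4. Whether tabularity itself is decidable there is recorded as open in [11] and [8].

*Local tabularity above Int.* By the Segerberg–Maksimova theorem, an extension of K4 is locally tabular exactly when it has finite depth. This gives a decision procedure above S4 [7, §12.4]. Above Int the criterion fails, and Mardaev [10] found continuum many pre-locally tabular logics. Whether local tabularity is decidable above Int is recorded as open in [1].

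### New results

The formula
$$\mathsf{bw}_n=\bigwedge_{i\le n}\Diamond p_i\to\bigvee_{i\ne j}\Diamond\bigl(p_i\wedge(p_j\vee\Diamond p_j)\bigr)$$
is valid in a transitive frame iff no point sees $n+1$ pairwise incomparable points.

**Theorem 1.** *From a Turing machine $M$ one can compute a finitely axiomatized logic $L_M\supseteq\mathsf{K4}\oplus\mathsf{bw}_2$ such that:*

- *if $M$ halts on the blank tape, then $L_M$ is tabular;*
- *otherwise, $L_M$ has infinitely many inequivalent variable-free formulas.*

*Consequently, tabularity and local tabularity are undecidable, indeed $\Sigma^0_1$-complete, above K4 and even above $\mathsf{K4}\oplus\mathsf{bw}_2$.*

**Theorem 2.** *Fix a finitely presented group $\Gamma$ with unsolvable word problem. From a word $w$ one can compute an intuitionistic formula $\varphi_w$ such that:*

- *if $w=1$ in $\Gamma$, then $\mathsf{Int}+\varphi_w$ is locally tabular;*
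- *otherwise, $\mathsf{Int}+\varphi_w$ has infinitely many inequivalent formulas in two variables.*

*Consequently, local tabularity is undecidable above Int.*

Section 5 shows that width two is optimal in Theorem 1. It also derives from a theorem of Wolter that tabularity is decidable for linear tense logics. This settles both question marks in Table 1 of [8].

The reductions in [6, 8] make the constructed logic collapse to a fixed tabular logic when a computation succeeds. This cannot work above K4 or Int, where coincidence with a fixed tabular logic is decidable. We instead force every sufficiently deep finitely generated frame to contain a long computation. A successful computation then bounds the depth, with a bound that depends on the length of the computation.

Simulating machines in frames and naming points by variable-free formulas are ideas of Thomason and Chagrov; see [7, Ch. 16]. Sections 3 and 4 are independent, and notation is local to each.

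## 2. Standard facts

Let $L$ extend K4 or Int. Its canonical frame in $k$ variables has finitely many points of each finite depth, and every point of infinite depth sees points of all finite depths [7, §8.6]. A point of finite depth generates a finite frame for $L$ whose algebra is $k$-generated. This gives the following.

**Fact A.** *If the finite rooted frames for $L$ with $k$-generated algebra have bounded depth, then $L$ has finitely many inequivalent formulas in $k$ variables.*

Locally tabular logics have the finite model property. We also use the Blok–Esakia theorem [7, §9.6].

**Fact B.** *Every normal extension of Grz is axiomatized over Grz by Gödel translations of intuitionistic formulas.*

Posets without infinite ascending chains validate Grz. A poset validates an intuitionistic formula iff it validates its Gödel translation. Groups as in Theorem 2 exist by the Novikov–Boone theorem [3].

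## 3. Proof of Theorem 1

We encode a computation in the way two chains see each other.

### 3.1. A sequence that reads its own past

**Lemma 3.1.** *From $M$ one can compute numbers $m\ge3$ and $n_0$, a set $H\subseteq\{0,\dots,m\}$, a function $\Lambda:\{0,\dots,m\}^{6m}\to\{0,\dots,m\}$, and a program for a sequence $d_n\in\{0,\dots,m\}$ such that, with $f(n)=\sum_{j<n}d_j$:*

*(a) $f(n)\le\max(0,n-2m)$ and $f(n+4m)>f(n)$ for all $n$;*

*(b) for $n\ge n_0$ we have $f(n)\ge6m$ and*
$$d_n=\Lambda(d_{n-2m},\dots,d_{n-1};\ d_{f(n)-2m},\dots,d_{f(n)+2m-1});$$

*(c) if $M$ halts, then $d_n\in H$ for infinitely many $n$, and otherwise for no $n$.*

*Proof.* We may assume that $M$ has a one-way infinite tape, starts at its left end, never tries to leave the tape, and repeats a halting configuration forever. Number the possible contents of a cell $1,\dots,\gamma$. A content is a tape symbol, together with a state if the head is present. Let $w_t$ list the contents of the first $t+3$ cells at time $t$, and put
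$$u_0u_1u_2\cdots=\#\#\#\,w_0\,\#\,w_1\,\#\,w_2\,\#\cdots .$$
Let $\pi(k)$ count the letters other than $\#$ among $u_0,\dots,u_{k-1}$. The word $w_t$ begins at position $k_t=|w_0|+\dots+|w_t|$, and
$$\pi(k_{t+1}+i)=k_t+i\qquad(0\le i\le|w_{t+1}|).$$

Hence, for $k\ge k_1$, the letter $u_k$ is determined by $u_{k-1},u_{\pi(k)-1},u_{\pi(k)},u_{\pi(k)+1}$ as follows. It is $\#$ iff $u_{\pi(k)-1}=\#$ and $u_{k-1}\ne\#$. Otherwise, it is a blank cell if $u_{\pi(k)}=\#$. In the remaining case it is given by the transition table applied to the three letters around $\pi(k)$, reading $\#$ as a blank cell.

Put $m=2\gamma+1$. Obtain $(d_n)$ by replacing each letter by a block of length $m$: replace $\#$ by $(0,\dots,0)$ and $s$ by $(m-s,s,0,\dots,0)$. Then $f(km)=m\pi(k)$. The first three blocks are zero, and no four consecutive blocks are zero. This gives (a).

An entry exceeds $\gamma$ iff it begins a nonzero block. So (c) holds when $H$ consists of the numbers $m-s$ for which $s$ contains a halting state.

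For (b), choose $n_0\ge mk_1$ with $f(n_0)\ge6m$. Let $n=km+i\ge n_0$, where $0\le i<m$. The first window in (b) contains the beginnings of two consecutive blocks, at least one of them nonzero. It therefore determines $i$, the letter $u_{k-1}$, and the sum of the first $i$ entries of block $k$. That sum is $f(n)-m\pi(k)\in[0,m]$. The second window thus contains blocks $\pi(k)-1,\pi(k),\pi(k)+1$ at known positions. These data determine $u_k$, and hence $d_n$. Let $\Lambda$ perform this decoding, with value $0$ where the decoding fails. ∎

### 3.2. The intended frame

The frame $\mathfrak A$ has points $\bullet$, $\circ$, and $a_n^\varepsilon$ for $n\in\omega$, $\varepsilon\in\{0,1\}$. Put
$$a_n^\varepsilon\,R\,a_j^\varepsilon\iff j<n,\qquad a_n^\varepsilon\,R\,a_j^{1-\varepsilon}\iff j<f(n).$$
The point $\bullet$ sees nothing and is seen by every $a_n^\varepsilon$. The point $\circ$ sees only itself. It is also seen by $a_0^1$ and by the points that see $a_0^1$.

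Since $f$ is nondecreasing and $f(n)\le n$, the frame is transitive. It is the union of the two chains $\{\bullet,a_0^0,a_1^0,\dots\}$ and $\{\circ,a_0^1,a_1^1,\dots\}$.

In any transitive frame, write $R(r)$ for the set of points seen by $r$. Write $x\parallel y$ if $x\ne y$ and neither point sees the other. Put
$$e=\Diamond\Box\bot,\qquad\lambda_n=\Diamond^ne\wedge\neg\Diamond^{n+1}e.$$
A point is *proper* if it satisfies $e$, and has *level* $n$ if it satisfies $\lambda_n$. A point that sees a proper point is proper. A point of level $n$ sees points of every smaller level and no other proper points. In $\mathfrak A$ the proper points are the $a_n^\varepsilon$, and $a_n^\varepsilon$ has level $n$.

Define variable-free formulas by $\chi_0^0=\lambda_0\wedge\Box\Box\bot$, $\chi_0^1=\lambda_0\wedge\neg\Box\Box\bot$, and
$$\chi_n^\varepsilon=\lambda_n\wedge\bigwedge_{j<n,\ \delta\in\{0,1\}}\pm\Diamond\chi_j^\delta\qquad(n>0),$$
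where the sign is positive iff $a_n^\varepsilon Ra_j^\delta$. By induction, $\chi_n^\varepsilon$ holds in $\mathfrak A$ exactly at $a_n^\varepsilon$. The formulas $\chi_n^0$ and $\chi_n^1$ are incompatible: for $n>0$ they disagree about $\Diamond\chi_{n-1}^0$.

### 3.3. Expressing universal sentences

Let $K(r)$ be the set of proper points of $R(r)$ that are incomparable with some proper point of $R(r)$. Write $xCy$ if $xRy$ and there is no $z$ in the frame with $xRzRy$. Regard $K(r)$ as a structure with the inherited relations $R$ and $C$.

**Lemma 3.2.** *From a universal sentence $\theta$ in $R,C,=$ one can compute a modal formula $\theta^*$ such that a transitive frame for $\mathsf{bw}_2$ validates $\theta^*$ iff $\theta$ holds in every nonempty $K(r)$.*

*Proof.* Put
$$\nu(p,q)=\Diamond p\wedge\Diamond q\wedge\Box\bigl(p\vee q\to e\wedge\neg(p\wedge q)\wedge\neg\Diamond(p\vee q)\bigr).$$
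If $\nu(p,q)$ holds at $r$, then the points of $R(r)$ satisfying $p\vee q$ form an antichain, so there are at most two of them. Thus within $R(r)$ the variables $p,q$ name two incomparable, irreflexive proper points. Conversely, any two such points can be named in this way.

We only apply the lemma to frames whose proper points are all irreflexive, and we take this as part of its hypothesis. For $\theta=\forall x_1\dots x_k\,\theta_0$, let $\theta^*$ be $\bigwedge_i\nu(p_i,q_i)\to\theta_0'$. Here $\theta_0'$ replaces $x_i=x_j$, $x_iRx_j$ and $x_iCx_j$, respectively, by
$$\Diamond(p_i\wedge p_j),\qquad\Diamond(p_i\wedge\Diamond p_j),\qquad\Diamond(p_i\wedge\Diamond p_j\wedge\neg\Diamond\Diamond p_j).$$
Under the premise, these formulas express the corresponding relations between the named points. ∎

Define the following existential formulas. For $k\ge0$, $S^k$ is the $k$-fold composite of $S$, and $S^{-k}$ is its converse.
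$$\begin{aligned}
S(x,y)&:\quad yCx\wedge\exists z\,(z\parallel x\wedge z\parallel y),\\
P(x,y)&:\quad x\parallel y\wedge\exists z\,(S(z,y)\wedge xRz),\\
D_s(x)&:\quad\exists x'yy'\,\bigl(S(x,x')\wedge P(x,y)\wedge P(x',y')\wedge S^s(y,y')\bigr),\\
D_s^k(x)&:\quad\exists y\,(S^k(x,y)\wedge D_s(y)).
\end{aligned}$$

Interpret them on the proper points of $\mathfrak A$. Two points incomparable with a common point lie in the same chain. Also, $a_n^{1-\varepsilon}$ is incomparable with both $a_n^\varepsilon$ and $a_{n+1}^\varepsilon$. It follows that:

- $S(a_n^\varepsilon,y)$ iff $y=a_{n+1}^\varepsilon$;
- $P(a_n^\varepsilon,y)$ iff $f(n)>0$ and $y=a_{f(n)}^{1-\varepsilon}$;
- $D_s(a_n^\varepsilon)$ iff $f(n)>0$ and $d_n=s$.

When they hold, the first two statements have witnesses of level at most $n$, and the third has witnesses of level at most $n+1$.

For every argument $(s_{-2m},\dots,s_{-1};t_{-2m},\dots,t_{2m-1})$ of $\Lambda$, with value $s$, take the universal closure of
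$$\begin{gathered}
S^{n_0}(v,x)\wedge S(x,x')\wedge P(x,y)\wedge\bigwedge_{-2m\le k<0}D^k_{s_k}(x)\wedge\bigwedge_{-2m\le k<2m}D^k_{t_k}(y)\\
{}\wedge S^{s-1}(y,z)\wedge S^s(y,z')\ \longrightarrow\ x'Rz\wedge\neg x'Rz'.
\end{gathered}\tag{R}$$
For every $s\in H$, take
$$\forall x\,\neg D_s(x).\tag{H}$$
These finitely many sentences are equivalent to universal ones.

### 3.4. The logic

Choose $N$ with $f(N)>n_0$. Let $L_M$ extend K4 by the following axioms.

- **A1.** $\mathsf{bw}_2$.
- **A2.** $\Diamond(e\wedge p)\to\Diamond(e\wedge p\wedge\neg\Diamond(e\wedge p))$.
- **A3.** $\neg e\to(p\to\Box p)$.
- **A4.** $\Diamond^Ne\to\Diamond\chi_{n_0}^0\wedge\Diamond\chi_{n_0}^1$.
- **A5.** $\nu(p,q)\wedge\nu(p,q')\wedge\Diamond(q\wedge\Diamond^mq')\wedge\Diamond^{4m+1}p\to\Diamond(\Diamond p\wedge\neg\Diamond q)$.
- **A6.** $\theta^*$, for every sentence $\theta$ in (R) and (H).

**Lemma 3.3.** *If $M$ does not halt, then $\mathfrak A$ validates $L_M$.*

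*Proof.* A1 and A3 are immediate. A2 holds because $R$ decreases the level of proper points. A4 holds because $N\ge f(N)>n_0$.

Suppose the premise of A5 holds at $r$. Then $p,q,q'$ name points $a_n^\varepsilon,a_j^{1-\varepsilon},a_{j'}^{1-\varepsilon}$, and
$$j\ge j'+m\ge f(n)+m\ge f(n+1).$$
So $a_{n+1}^\varepsilon$ sees $a_n^\varepsilon$ but not $a_j^{1-\varepsilon}$, and it suffices to show that $r$ sees $a_{n+1}^\varepsilon$. Choose $z$ with $rR^{4m}zRa_n^\varepsilon$. If $r$ or $z$ lies in chain $\varepsilon$, the claim is clear. Otherwise $z=a_h^{1-\varepsilon}$ and $r=a_{h'}^{1-\varepsilon}$ with $h'\ge h+4m$. Then $f(h')>f(h)>n$, and the claim again follows.

On the proper points of $\mathfrak A$, the premise of (R) forces $x=a_n^\varepsilon$ with $n\ge n_0$. By Lemma 3.1(b), it also forces $s=d_n$. Hence
$$x'=a_{n+1}^\varepsilon,\qquad z=a_{f(n+1)-1}^{1-\varepsilon},\qquad z'=a_{f(n+1)}^{1-\varepsilon},$$
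and the conclusion holds. The sentences (H) hold by Lemma 3.1(c). Universal sentences pass to the substructures $K(r)$, so A6 is valid. ∎

Now consider any finite frame for $L_M$. Applying A2 to singletons shows that its proper points are irreflexive. So Lemma 3.2 applies, and every proper point has a level. By A1, each $R(r)$ has at most two points of each level.

Suppose $r$ satisfies $\Diamond\chi_n^0\wedge\Diamond\chi_n^1$. Then each $\chi_j^\delta$ with $j\le n$ holds at exactly one point of $R(r)$. These are all the points of level at most $n$ in $R(r)$, and $R$ relates them as in $\mathfrak A$. The same is true of $C$, because a point between two of them is again one of them.

**Lemma 3.4.** *Let $n\ge n_0$. In a finite frame for $L_M$, every point of level at least $N_n=N+4m(n-n_0)$ satisfies $\Diamond\chi_n^0\wedge\Diamond\chi_n^1$.*

*Proof.* For $n=n_0$ use A4. Assume the claim for $n$, and let $r$ have level at least $N_n+4m$. Identify the points of level at most $n$ in $R(r)$ with the corresponding $a_j^\delta$. In $4m$ steps, $r$ reaches a point of level at least $N_n$. That point sees both $a_n^0$ and $a_n^1$.

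Since $f(n)\le n-2m$, we may apply A5 at $r$ with $p,q,q'$ naming $a_n^\varepsilon,a_n^{1-\varepsilon},a_{n-m}^{1-\varepsilon}$. We obtain a point of $R(r)$ that sees $a_n^\varepsilon$ but not $a_n^{1-\varepsilon}$. It equals or sees a point $x_\varepsilon$ of level $n+1$. This point does not see $a_n^{1-\varepsilon}$, so it must see $a_n^\varepsilon$.

Thus $x_0\ne x_1$, and all points of level at most $n+1$ in $R(r)$ belong to $K(r)$. Moreover, $S(a_n^\varepsilon,x_\varepsilon)$ holds in $K(r)$, with witness $a_n^{1-\varepsilon}$.

Apply the sentence (R) for the two windows in Lemma 3.1(b), with
$$v=a_{n-n_0}^\varepsilon,\quad x=a_n^\varepsilon,\quad x'=x_\varepsilon,\quad y=a_{f(n)}^{1-\varepsilon},\quad z=a_{f(n+1)-1}^{1-\varepsilon},\quad z'=a_{f(n+1)}^{1-\varepsilon}.$$
All indices in the windows lie in $[4m,n-1]$, where $f$ is positive. Hence every premise other than $S(x,x')$ holds in $\mathfrak A$ with parameters and witnesses of level at most $n$. It therefore holds in $K(r)$.

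We conclude that $x_\varepsilon$ sees $z$ but not $z'$. By transitivity, for $j\le n$ it sees $a_j^{1-\varepsilon}$ exactly when $j<f(n+1)$. So it satisfies $\chi_{n+1}^\varepsilon$. ∎

**Proof of Theorem 1.** If $M$ does not halt, Lemma 3.3 shows that the formulas $\lambda_n$ are pairwise inequivalent in $L_M$.

If $M$ halts, choose $n\ge n_0$ with $d_n\in H$. Suppose a finite frame for $L_M$ had a point $r$ of level at least $N_{n+1}$. By Lemma 3.4, $D_{d_n}$ would hold at some point of $K(r)$, contrary to (H). So levels are uniformly bounded.

By A3, an improper point sees no other point. Hence $R(r)$ contains at most two improper points, and at most two points of each level. The finite rooted frames for $L_M$ therefore have bounded size. By Fact A, $L_M$ has the finite model property. So it is the logic of finitely many finite frames, and hence of their disjoint union.

Finally, both properties are $\Sigma^0_1$ above K4, since each is equivalent to the derivability of some member of a computable sequence of formulas [7, §§12.1, 12.4]. ∎

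## 4. Proof of Theorem 2

We build a layered poset $F$ in which fixed terms perform multiplication in $\Gamma$ on certain pairs of sets, called *states*. We then describe a finite pattern, called a *seed*. In $F$, every seed generates a state. On the other hand, under a simple axiom, every sufficiently deep finitely generated poset contains a seed. This lets finitely many axioms force a group computation in every such poset.

### 4.1. Universal sentences about subsets

For a poset $P$, let $P^+$ be the Boolean algebra of all its subsets with the downward closure operation ${\downarrow}$. Terms and first-order formulas in this section are in that signature. For $r\in P$, the map $X\mapsto X\cap{\uparrow}r$ is a homomorphism $P^+\to({\uparrow}r)^+$.

**Lemma 4.1.** *From a universal sentence $\Phi$ one can compute an intuitionistic formula $\varphi$ such that a poset without infinite ascending chains validates $\varphi$ iff $({\uparrow}r)^+\models\Phi$ for every point $r$.*

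*Proof.* Read terms as modal formulas, with $\Diamond$ for ${\downarrow}$. In the matrix of $\Phi$, replace each equation $s=t$ by $\Box(s\leftrightarrow t)$. The resulting formula $\psi$ is valid at $r$ iff $({\uparrow}r)^+\models\Phi$.

Since derivations are finite, Fact B gives an intuitionistic formula $\varphi$ whose Gödel translation axiomatizes $\mathsf{Grz}\oplus\psi$ over Grz. We find one by enumerating formulas and derivations in both directions. ∎

We use the following abbreviations.

- $\partial X={\downarrow}X\setminus X$.
- $X\prec Y$ means $\varnothing\ne X\subseteq\partial Y$.
- $X\parallel Y$ means that $X,Y$ are nonempty and $X\cap{\downarrow}Y=Y\cap{\downarrow}X=\varnothing$.
- $\mathrm{Ch}_k(X,Y)$, for $k\ge1$, means that there are $Z_0\prec\dots\prec Z_k$ with $Z_0\subseteq X$ and $Z_k\subseteq Y$.

The last condition is existential. It holds iff there is a chain $z_0<\dots<z_k$ with $z_0\in X$ and $z_k\in Y$.

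### 4.2. The poset

Take a finite monoid presentation of $\Gamma$ on letters $1,\dots,n-1$, with $n\ge3$. Add a letter $0$ representing the identity, and put $I=\{0,\dots,n-1\}$. Addition of letters is modulo $n$. Write $[u]\in\Gamma$ for the value of a word $u$. Input words $w$ use the letters $1,\dots,n-1$.

Let $\mathcal R$ consist of the pairs $(0i,i0)$ and the defining relations, padded with $0$'s so that their two sides have equal length. If $[w]=1$, then
$$0^qw\text{ and }0^{q+|w|}\text{ are connected by }\mathcal R\text{-replacements, for some }q.\tag{1}$$
To see this, take a derivation of the empty word from $w$ and pad all its words to a common length.

Put $V=\Gamma\times I$. This set is infinite, since $\Gamma$ has unsolvable word problem. For $x=(y,j)\in V$ and $i\in I$, put $x\cdot i=(y[i],i)$.

Let $p=2n+5$, and take new symbols $g_i$ for $i\in I$. For $t\in\omega$, set
$$V_t=V\cup\{g_i:2i+4<(t\bmod p)\},\qquad F_t=\{v^t:v\in V_t\}.$$
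The poset $F$ is the disjoint union of the *levels* $F_t$. Each level is an antichain, and $F_0$ is the top level. Every point of $F_{t'}$ is below every point of $F_t$ when $t'\ge t+2$.

The order between $F_t$ and $F_{t+1}$ is called *step $t$*. There are three kinds of step, with congruences taken modulo $p$.

- **Birth**, when $t\equiv2i+4$ for some $i\in I$. For $v\in V_t$, the point $v^{t+1}$ is below $v^t$ and no other point of $F_t$. The new point $g_i^{t+1}$ is below all of $F_t$.
- **Product**, when $t\equiv p-1$. The point $(z,i)^{t+1}$ is below all points of $F_t$ except $g_i^t$ and those $x^t$, $x\in V$, with $x\cdot i=(z,i)$.
- **Copy**, otherwise. The point $v^{t+1}$ is below all points of $F_t$ except $v^t$.

Transitivity is automatic, and there are no infinite ascending chains. Steps congruent to $0,1,2,3$ are copy steps. So is every step following a birth step, including those congruent to $p-2$.

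For nonempty $X\subseteq F$, let $\tau X$ be the least $t$ such that $X$ meets $F_t$. Then
$$X\prec Y\Rightarrow\tau X>\tau Y,\qquad X\parallel Y\Rightarrow X\subseteq F_{\le\tau Y+1}.\tag{2}$$

**Lemma 4.2.** *Let $t\equiv0$, $o\in\{0,3\}$, and $x\ne x'$ in $V$. For every $i\in I$, the singletons of*
$$x^{t+p-2},\quad g_i^{t+p-2},\quad x^{t+p-1},\quad g_i^{t+p-1},\quad(x\cdot i)^{t+p},\quad(x\cdot i)^{t+p+1}$$
*are values at $(\{x^{t+o}\},\{x'^{\,t+o}\})$ of terms independent of $t,x,x'$.*

*Proof.* We proceed one step at a time. Suppose we have the singletons of two distinct points $a^s,b^s$, and of a point $v^s$, which may be one of them.

At a copy step,
$$F_{>s}=\partial\{a^s,b^s\},\qquad\{v^{s+1}\}=F_{>s}\setminus{\downarrow}v^s.$$

At the birth of $g_i$, put $E={\downarrow}a^s\cap{\downarrow}b^s=\{g_i^{s+1}\}\cup F_{>s+1}$. Then
$$\{v^{s+1}\}=\partial\{v^s\}\setminus E,\qquad\{g_i^{s+1}\}=E\setminus\partial\{a^{s+1},b^{s+1}\}.$$
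The second equation holds because step $s+1$ is a copy step.

At the product step we have all the singletons $\{g_i^s\}$, and
$$F_{>s}=\partial\{g_0^s,g_1^s\},\qquad\{(x\cdot i)^{s+1}\}=F_{>s}\setminus({\downarrow}x^s\cup{\downarrow}g_i^s).$$
One more copy step finishes the proof. ∎

### 4.3. States

Let $\mathrm{Next}(X,Y)$ be the formula
$$\exists Q\,Q'\ (Q\parallel X\ \wedge\ X\parallel Y\ \wedge\ Y\prec Q'\prec Q).$$
In $F^+$ it implies $X\subseteq F_s$ and $Y\subseteq F_{s+1}$, where $s=\tau Q+1$. Indeed, (2) gives $X\subseteq F_{\le s}$, $\tau Y\ge s+1$ and $Y\subseteq F_{\le\tau X+1}$.

In any poset, call $\sigma=(Y_0,Y_1)$ a *state* if there are sets $X,G_0,G_1,G_2,Y_2,Y_0',Y_1'$ such that:

- $X,G_0,G_1,G_2$ are pairwise disjoint, and $Y_0\cap Y_1=\varnothing$;
- $\mathrm{Next}(X,Y_j)$ and $\mathrm{Next}(G_j,Y_j)$ for $j=0,1,2$;
- $Y_0\prec G_1$ and $Y_0\prec G_2$;
- $\mathrm{Next}(Y_j,Y_j')$ for $j=0,1$.

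Write this condition as $\exists\bar W\,\theta(\sigma,\bar W)$ with $\theta$ quantifier-free. The tuple $\bar W$ includes the witnesses for each occurrence of $\mathrm{Next}$. The *head* of a pair $\sigma$ is its first component, written $\operatorname{hd}\sigma$.

**Lemma 4.3.** *(a) Every state in $F^+$ is a pair of distinct singletons in one level $t\equiv0$.*

*(b) For $o\in\{0,3\}$ and $i\in I$ there are tuples of terms $T_i^o,\bar W_i^o$ with the following property. For $\sigma=(\{x^{t+o}\},\{x'^{\,t+o}\})$ as in Lemma 4.2,*
$$T_i^o(\sigma)=\bigl(\{(x\cdot i)^{t+p}\},\{(x\cdot(i+1))^{t+p}\}\bigr),$$
*the formula $\theta(T_i^o(\sigma),\bar W_i^o(\sigma))$ holds, and all its arguments are contained in $F_{\le t+p+1}$.*

*Proof.* (a) For some $s$, the sets $X,G_j$ lie in $F_s$ and the sets $Y_j$ lie in $F_{s+1}$. A point of $Y_0$ is below two points of $F_s$, taken from $G_1$ and $G_2$. It fails to be below two others, taken from $X$ and $G_0$. This happens only at a product step. So $s+1\equiv0$, and step $s+1$ is a copy step. Now $\mathrm{Next}(Y_j,Y_j')$ forces $Y_j$ to be a singleton for $j=0,1$.

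(b) Put $s=t+p-1$, and take
$$X=\{x^s\},\quad G_j=\{g_{i+j}^s\},\quad Y_j=\{(x\cdot(i+j))^{s+1}\},\quad Y_j'=\{(x\cdot(i+j))^{s+2}\}.$$
The disjointness conditions and $Y_0\prec G_1,G_2$ hold. With $j'=(j+1)\bmod3$, the following sets witness the other conditions.

| Condition | $Q$ | $Q'$ |
|---|---|---|
| $\mathrm{Next}(X,Y_j)$ | $\{x^{s-1}\}$ | $G_{j'}$ |
| $\mathrm{Next}(G_j,Y_j)$ | $\{g_{i+j}^{s-1}\}$ | $G_{j'}$ |
| $\mathrm{Next}(Y_j,Y_j')$ | $G_j$ | $Y_{j'}$ |

Lemma 4.2 supplies terms for all these sets. ∎

Write $T_i,\bar W_i$ for $T_i^0,\bar W_i^0$. Extend the notation to words by $T_{ui}=T_i\circ T_u$, with the identity for the empty word.

### 4.4. Seeds

A *fork* for a set $Y$ consists of sets $H,U,U',Z$ such that $H$ is an upset containing $Y$ and
$$Y\prec U\prec Z,\qquad Y\prec U',\qquad U'\cap{\downarrow}Z=\varnothing,\qquad H\cap{\downarrow}U'\subseteq U'\cup Y.$$

Put $h=2p+6$. A *seed* $\bar S$ consists of sets $A_k,B_k$ for $0\le k\le h$, together with a fork for each of these sets, such that:

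- $A_k\parallel B_k$ for every $k$;
- for every $k<h$, either $A_k\prec A_{k+1}$ and $B_k=B_{k+1}$, or $B_k\prec B_{k+1}$ and $A_k=A_{k+1}$.

Being a seed is a quantifier-free condition.

**Lemma 4.4.** *There is a finite set $\mathcal B$ of pairs $(T,\bar W)$ of tuples of terms with the following property. For every seed $\bar S$ in $F^+$ there are $(T,\bar W)\in\mathcal B$ and $t<\tau A_0$ such that $\theta(T(\bar S),\bar W(\bar S))$ holds, all its arguments are contained in $F_{\le t+p+1}$, and $\operatorname{hd}T(\bar S)\subseteq F_{t+p}$.*

*Proof.* We first locate four copy steps crossed by the seed. By (2), $\tau A_k$ and $\tau B_k$ differ by at most one, and their sum strictly decreases with $k$. Put $\mu_k=\min(\tau A_k,\tau B_k)$. Then $\mu_h\le\mu_0-p-3$. So the interval $[\mu_h,\mu_0-1]$ contains $t,\dots,t+3$ for some $t\equiv0$.

Let $s$ be one of these four numbers, and take the least $k$ with $\mu_k\le s$. Then $k>0$, and the set retained from stage $k-1$ has $\tau$-value greater than $s$. We can therefore name the sets $A_k,B_k$ as $X_s,Y_s$ in such an order that $\tau X_s=s$ and $\tau Y_s=s+1$. Since $X_s\parallel Y_s$ and step $s$ is a copy step, there is $v\in V$, depending on $s$, with
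$$X_s\cap F_s=\{v^s\},\qquad Y_s=\{v^{s+1}\},\qquad{\downarrow}X_s\cup Y_s=\{v^s\}\cup F_{>s}.\tag{3}$$

Next we recover a whole level. Let $s\in\{t+2,t+3\}$. The set $Y_{s-2}$ is a singleton in $F_{s-1}$, so $\partial Y_{s-2}$ is $F_{\ge s}$ with one point of $F_s$ removed. By (3),
$$E_s=\partial Y_{s-2}\setminus({\downarrow}X_s\cup Y_s)$$
is $F_s$ with at most two points removed. Hence $\partial E_s=F_{>s}$, and
$$F_{t+3}=\partial E_{t+2}\setminus\partial E_{t+3}.$$

Finally, we obtain two singletons in that level. Put $s=t+3$, write $Y_s=\{x^{s+1}\}$, and let $H,U,U',Z$ be the fork for $Y_s$. By (3), $X_s\cap F_s=\{x^s\}$. Since step $s-1$ is a copy step, each point of $F_{<s}$ is above all but at most one point of $F_s$.

Choose $u\in U'$ with $x^{s+1}<u$. If $u\notin F_s$, there is $v\in F_s$ with $x^{s+1}<v<u$. Then $v\in H\cap{\downarrow}U'$, so $v\in U'$. In either case, $U'$ contains a point of $F_s$ other than $x^s$.

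On the other hand, $Y_s\prec U\prec Z$ gives $\tau Z<s$. Since $U'\cap{\downarrow}Z=\varnothing$, the set $U'$ contains at most one point of $F_s$. Thus
$$(X_s\cap F_s,\ U'\cap F_s)$$
is a pair of distinct singletons in level $t+3$, given by terms in $\bar S$. Apply $T_0^3$ and $\bar W_0^3$ to this pair.

The resulting terms depend only on which components of the seed were chosen as $X_s,Y_s$ for $t\le s\le t+3$. There are finitely many such choices. ∎

### 4.5. The axioms

Let $m$ be the maximum of $|w|$ and the lengths of the words in $\mathcal R$, and put $c=p(m+1)+3$. Say that a set $X$ *has room* if $\mathrm{Ch}_c(\mathbf1,X)$, where $\mathbf1$ denotes the whole poset.

Let $\Phi_w$ be the conjunction of the following statements.

**B1.** There are no sets with $Z_0\prec Z_1\prec Z_2\prec Z_3$, $X\parallel Z_0$ and $X\parallel Z_3$.

**B2.** If $\bar S$ is a seed and $A_0$ has room, then for some $(T,\bar W)\in\mathcal B$,
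$$\theta(T(\bar S),\bar W(\bar S))\ \wedge\ \neg\mathrm{Ch}_{p+1}(\operatorname{hd}T(\bar S),A_0).$$

The remaining statements are required for every state $\sigma$ whose head has room.

**B3.** $\theta(T_i(\sigma),\bar W_i(\sigma))\wedge\neg\mathrm{Ch}_{p+1}(\operatorname{hd}T_i(\sigma),\operatorname{hd}\sigma)$, for all $i\in I$.

**B4.** $T_{ui}(\sigma)=T_{vi}(\sigma)$, for all $(u,v)\in\mathcal R$ and $i\in I$.

**B5.** $T_{w0}(\sigma)\ne T_{0^{|w|+1}}(\sigma)$.

The choice from $\mathcal B$ is a finite disjunction, and all existential quantifiers over sets occur negatively. So $\Phi_w$ is equivalent to a universal sentence, computable from $w$. Let $\varphi_w$ be the formula given by Lemma 4.1.

### 4.6. The case $[w]\ne1$

We show that $({\uparrow}r)^+\models\Phi_w$ for every $r\in F$. For subsets of ${\uparrow}r$, the conditions $\prec$, $\parallel$, $\mathrm{Ch}_k$, $\theta$ and being a seed mean the same in $({\uparrow}r)^+$ as in $F^+$.

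B1 follows from (2), since a counterexample would give $\tau Z_3+3\le\tau Z_0\le\tau X+1\le\tau Z_3+2$.

If $X$ has room in ${\uparrow}r$, then $r$ has level at least $\tau X+c$. Hence
$$F_{\le\tau X+p(m+1)+1}\subseteq{\uparrow}r.$$
By Lemmas 4.3 and 4.4, under the premises of B2–B5, the values in $F^+$ of the tuples of terms in their conclusions lie inside ${\uparrow}r$. Restriction to ${\uparrow}r$ is a homomorphism, so these tuples have the same values in $({\uparrow}r)^+$. It therefore suffices to check the conclusions in $F^+$.

B2 and B3 follow from Lemmas 4.4 and 4.3, because a chain of $p+1$ steps changes the level by at least $p+1$.

Suppose $\sigma$ has head $\{(y,j)^t\}$. Then $T_{ui}(\sigma)$ consists of the singletons of $(y[u][i],i)$ and $(y[u][i+1],i+1)$ in level $t+p(|u|+1)$. This proves B4. It also proves B5, since $y[w]\ne y$.

Thus $F$ validates $\varphi_w$. Let $\mathcal H$ be the Heyting algebra of upsets generated by two distinct singletons in $F_0$. The Boolean algebra generated by $\mathcal H$ is closed under ${\downarrow}$. Indeed, its members are finite unions of differences $U\setminus U'$ with $U,U'\in\mathcal H$, and ${\downarrow}(U\setminus U')$ is the complement of $U\to U'$.

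Iterating $T_0$ shows that this Boolean algebra contains singletons in infinitely many levels. So $\mathcal H$ is infinite, and $\mathsf{Int}+\varphi_w$ has infinitely many inequivalent formulas in two variables.

### 4.7. The case $[w]=1$

Let $P$ be a finite rooted poset validating $\varphi_w$ whose Heyting algebra of upsets has $k$ generators. Then $P^+\models\Phi_w$. Let $d(x)$ be the greatest number of steps in a chain going up from $x$, and let $D$ be the depth $d$ of the root. Take $q$ from (1), and put
$$b=3h+7,\qquad J=(3k+1)b,\qquad N=q+|w|+1.$$
We prove that
$$D<J+(N+1)(p+2)+c+2.\tag{4}$$
By Fact A, this implies local tabularity. Suppose that (4) fails.

**Step 1: depth controls the order.** We claim that
$$d(x)\ge d(y)+3\ \Rightarrow\ x<y.\tag{5}$$
Take $x=z_0<z_1<z_2<z_3$ with $d(z_i)=d(x)-i$. No $z_i$ is strictly above $y$. If $x\not<y$, then no $z_i$ is below or equal to $y$ either. The singletons of these points then contradict B1.

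By (5), an immediate successor of $x$ has depth at least $d(x)-3$. Also, going up $j-1$ steps, each lowering the depth by one, and then applying (5) gives
$$d(x)\ge d(y)+j+2\ \Rightarrow\ \mathrm{Ch}_j(\{x\},\{y\})\qquad(j\ge1).\tag{6}$$

**Step 2: a band of constant colour.** The *colour* of a point is the set of generators containing it. Let $\delta$ be the greatest depth of a point in a nonempty generator. By (5), that generator contains every point of depth at most $\delta-3$. It contains no point of depth greater than $\delta$.

Discard the values $\delta-2,\delta-1,\delta$ for each nonempty generator. One of the $3k+1$ intervals $[jb,(j+1)b-1]$, $0\le j\le3k$, contains no discarded value. Call it $[a,a+b-1]$, and call the set of points with depth in this interval the *band*. All points of the band have the same colour, and their depths are less than $J$.

We use the usual colouring argument of Esakia and Grigolia. Two points of the same colour satisfy the same formulas in the generators if one is the only immediate successor of the other, or if they have the same strict successors. Since upsets separate points, neither can happen for distinct points. Consequently:

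- **(α)** Every point with depth in $[a+3,a+b-1]$ has at least two immediate successors, and they lie in the band.
- **(β)** Of any two incomparable points of the band, one has an immediate successor incomparable with the other.

For (β), the two points have different strict successors. So one of them, say $u$, has an immediate successor $z$ that is not above the other, $u'$. Also $z\le u'$ is impossible, since it would give $u<u'$.

**Step 3: a seed.** Take a point of depth $a+b-1$ and two of its immediate successors. Apply (β) $h$ times, each time replacing one point of the pair by its immediate successor. All points obtained have depth at least
$$a+b-4-3h=a+3,$$
so the process stays in the band. The singletons of the successive pairs are the sets $A_j,B_j$, for $0\le j\le h$.

Let $y$ be any of these points. By (α) and (β), it has immediate successors $u,u'$ such that some $z>u$ is incomparable with $u'$. Then ${\uparrow}y,\{u\},\{u'\},\{z\}$ is a fork for $\{y\}$.

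We have constructed a seed in which the point of $A_0$ has depth less than $J$.

**Step 4: the computation.** By (6) and the failure of (4), a set has room whenever it contains a point of depth at most $J+(N+1)(p+2)$. Again by (6), $\neg\mathrm{Ch}_{p+1}(X,Y)$ implies $d(x)\le d(y)+p+2$ for all $x\in X$ and $y\in Y$.

So B2 gives a state $\sigma$ whose head consists of points of depth at most $J+p+2$. Heads of states are nonempty. Induction using B3 now shows that, for every word $u$ of length at most $N$, the pair $T_u(\sigma)$ is a state whose head consists of points of depth at most $J+(|u|+1)(p+2)$. All these heads have room.

By (1), the words $0^qw0$ and $0^N$ are connected by $\mathcal R$-replacements that do not touch the last letter. Each replaced subword is therefore followed by a letter. Applying B4 at the state reached just before that subword shows that the replacement preserves the value at $\sigma$. Hence
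$$T_{0^qw0}(\sigma)=T_{0^N}(\sigma).$$
This contradicts B5 for the state $T_{0^q}(\sigma)$. So (4) holds, and Theorem 2 is proved. ∎

## 5. Linear frames

The following complement to Theorem 1 is an easy consequence of known results. Here $\mathsf{K4.3}=\mathsf{K4}\oplus\mathsf{bw}_1$, and $\mathsf{Lin}_t$ is the tense logic of linear transitive frames.

**Proposition 5.1.** *Tabularity and local tabularity are decidable above K4.3. Tabularity is decidable above $\mathsf{Lin}_t$.*

*Proof.* The finite rooted frames for K4.3, and the finite connected frames for $\mathsf{Lin}_t$, are finite chains of clusters. Let the additional axiom $\varphi$ have $k$ variables. Its validity is unchanged when a cluster with more than $2^k$ points is replaced by a reflexive cluster with exactly $2^k$ points.

Chains whose clusters have at most $2^k$ points are words over a finite alphabet. Validity of $\varphi$ is a monadic second-order property of such words. By Büchi's theorem [4], we can compute a finite automaton for the language of validating chains.

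This language is finite iff the finite validating chains have bounded depth. Above K4.3, that is equivalent to local tabularity, by Fact A and the Segerberg–Maksimova theorem.

There are only finitely many finite validating chains iff the language is finite and none of its words contains a reflexive cluster of size $2^k$. This condition is decidable. The logic is tabular iff this condition holds and the logic has the finite model property. Above K4.3, the condition already implies the finite model property, by Fact A. Above $\mathsf{Lin}_t$, it is decidable whether a finitely axiomatized logic has the finite model property [12]. ∎

Local tabularity above Int is a $\Pi^0_2$ property. We have not determined its exact degree of unsolvability.
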